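# Omega theorems for the argument of the Riemann zeta function without the Riemann Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $S(t)=\Omega_\pm\big((\log t/\log\log t)^{1/2}\big)$. Montgomery proved this in 1977 assuming the Riemann Hypothesis, and the best unconditional exponent, due to Tsang (1986), was $1/3$. We also remove the Riemann Hypothesis from the corresponding results for $S_1(t)$, for $S(t+h)-S(t)$, and for $r$-gaps between zeros. The main tool is a version of Selberg's zero-density theorem in which the zeros are weighted by an arbitrary Dirichlet polynomial of length $T^{1/2-\varepsilon}$.

## 1. Introduction

Let $N(t)$ count the zeros $\rho=\beta+i\gamma$ of $\zeta(s)$ with $0<\gamma\le t$. Zeros are always counted with multiplicity. Then
$$N(t)=\frac t{2\pi}\log\frac t{2\pi e}+\frac78+S(t)+O(1/t),\qquad S(t)=\frac1\pi\operatorname{Im}\log\zeta(\tfrac12+it),\tag{1}$$
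where $\log\zeta$ is defined by horizontal continuation from the right and $t$ is not an ordinate. Put $S_1(t)=\int_0^tS(u)\,du$ and $\log_2=\log\log$. With $\gamma_1\le\gamma_2\le\cdots$ the positive ordinates, put
$$\lambda_r=\limsup_{n\to\infty}\frac{\gamma_{n+r}-\gamma_n}{2\pi r/\log\gamma_n},\qquad \mu_r=\liminf_{n\to\infty}\frac{\gamma_{n+r}-\gamma_n}{2\pi r/\log\gamma_n}.$$

### Previous results

Selberg [Se1] proved that $S(t)=\Omega_\pm((\log t)^{1/3}(\log_2t)^{-7/3})$. The best unconditional results are due to Tsang [T1]:
$$S(t)=\Omega_\pm\Big(\Big(\frac{\log t}{\log_2t}\Big)^{1/3}\Big),\qquad S_1(t)=\Omega_-\Big(\frac{(\log t)^{1/3}}{(\log_2t)^{4/3}}\Big),$$
$$\sup_{T\le t\le2T}\pm\big(S(t+h)-S(t)\big)\gg(h\log T)^{1/3}\qquad\Big(\frac1{\log T}\le h\le\frac1{\log_2T}\Big).$$
He also proved $S_1(t)=\Omega_+((\log t)^{1/2}(\log_2t)^{-3/2})$ [T2]. Dobner [D] bounded from below the measure of the set where $\pm S(t)\ge V$, for $V\ll(\log T/\log_2T)^{1/3}$. He also explained why the known information on zeros stops the method there.

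Under the Riemann Hypothesis (RH), the exponent $1/3$ becomes $1/2$. This is due to Montgomery [M] for $S(t)$, and to Selberg and Tsang for $S_1(t)$ and $S(t+h)-S(t)$; see [T1]. For $S$ and $S_1$ on the longer ranges $[T^b,T]$, RH gives a further factor $\sqrt{\log\log\log T}$ [BS, CM, Zs]. A recent account is in [Zs].

Selberg announced that $\lambda_r\ge1+cr^{-\alpha}$ and $\mu_r\le1-cr^{-\alpha}$, with $\alpha=2/3$ unconditionally and $\alpha=1/2$ on RH. Proofs were given by Conrey and Turnage-Butterbaugh [CT] on RH and by Inoue [I] in both cases. The unconditional exponent is still $2/3$ in the recent work [Zt]. On RH, Inoue, Kobayashi and Toma [IKT] obtained $c=\sqrt2-o(1)$ for large $r$.

### New results

Everything below is unconditional, and each statement with $\pm$ holds for both signs.

**Theorem 1.** As $T\to\infty$,
$$\sup_{T\le t\le2T}\pm S(t)\ge\Big(\frac1{\pi\sqrt2}-o(1)\Big)\sqrt{\frac{\log T}{\log_2T}},\qquad
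\sup_{T\le t\le2T}\pm S_1(t)\ge\Big(\frac1{\pi\sqrt6}-o(1)\Big)\frac{\sqrt{\log T}}{(\log_2T)^{3/2}}.$$
More generally, fix $\theta\in\mathbb R$ and $\kappa\ge0$, and let $\sigma=\frac12+\kappa/\log_2T$. With $c_\kappa=\int_1^\infty e^{-2\kappa u}u^{-2}\,du$,
$$\sup_{T\le t\le2T}\operatorname{Re}\big(e^{-i\theta}\log\zeta(\sigma+it)\big)\ge(1-o(1))\sqrt{\frac{c_\kappa\log T}{2\log_2T}}.\tag{2}$$

**Theorem 2.** For every $\varepsilon>0$ there is $C$ such that, for $T\ge C$ and $C/\log T\le h\le1/(C\log_2T)$,
$$\sup_{T\le t\le2T}\pm\big(S(t+h)-S(t)\big)\ge(1-\varepsilon)\sqrt{\frac{h\log T}{2\pi}}.$$

**Corollary 3.** As $r\to\infty$,
$$\lambda_r\ge1+\frac{1-o(1)}{\sqrt r},\qquad\mu_r\le1-\frac{1-o(1)}{\sqrt r}.$$
Selberg's inequalities hold with $\alpha=1/2$ and an absolute constant $c>0$ for all $r\ge1$.

**Theorem 4.** There are absolute constants $c,C>0$ such that, for large $T$ and $\log_2T\le V\le c\sqrt{\log T/\log_2T}$,
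$$\operatorname{meas}\{t\in[T,2T]:\pm S(t)\ge V\}\ge T\exp\Big(-\frac{CV^2}{\log Y}\Big),\qquad Y=\frac{\log T}{V^2\log V}.$$

We do not obtain the extra factor $\sqrt{\log\log\log T}$ known under RH.

All these results come from one density theorem. Let $\mathcal R_\delta$ be the space of Dirichlet polynomials $R(t)=\sum_{n\le T^\delta}a(n)n^{-it}$ with arbitrary complex coefficients, and put $\|R\|^2=\sum|a(n)|^2$.

**Theorem 5.** Fix $0<\delta<\frac12$ and put $\Delta=\frac{1-2\delta}{16}\log T$. For large $T$ and every $R\in\mathcal R_\delta$,
$$\sum_{\substack{\beta>1/2\\T/2\le\gamma\le5T/2}}\sinh\big(\Delta(\beta-\tfrac12)\big)\,|R(\gamma)|^2\ll_\delta T\log T\,\|R\|^2.$$

For $R=1$ this is Selberg's density theorem [Se1], apart from the constant in the exponent. In general it says that no resonator in $\mathcal R_\delta$ can concentrate on zeros off the critical line.

### Method

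The starting point is an idea of Sourmelidis [Sm], who removed RH from a theorem on simultaneous large values of $L$-functions. He runs Heath-Brown's convexity argument [HB] with Soundararajan's resonator [So] inside the integrals. The error in a Dirichlet polynomial approximation is tiny far to the right, and convexity carries this saving towards the critical line. In this way twisted mean values replace information about zeros.

We apply this idea to the error $\zeta M-1$, where $M$ is a mollifier, and add two ingredients. The first is a mollifier whose twisted second moment is bounded uniformly over all resonators (§3). The second is to interpolate the operator $R\mapsto(\zeta M-1)R$, in the manner of Stein, so that the resonator stays fixed while $\sigma$ moves (§4).

## 2. Notation and quoted results

In §§3–5 we fix $0<\delta<\frac12$, allow implied constants to depend on $\delta$, and take $T$ large. Put
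$$\ell=2\Delta,\qquad X=e^\ell,\qquad\text{so that }X^4=T^{1/2-\delta}.$$
We often use *shift invariance*: if $R\in\mathcal R_\delta$ and $u\in\mathbb R$, then $R(\cdot+u)$ lies in $\mathcal R_\delta$ and has the same norm.

Besides standard facts from [Ti], we use the following three results.

**(A) Mean values** (Montgomery–Vaughan [MV], polarized). If $A(t)=\sum_{n\le L}a_nn^{-it}$, $B(t)=\sum_{n\le L}b_nn^{-it}$ and $I$ is an interval, then
$$\int_IA\overline B\,dt=|I|\sum a_n\overline{b_n}+O(L\|A\|\|B\|).$$

**(B) Selberg's lemma** ([Se2, Lemma 14]; see also [CS, Lemma 2.1]). Let $H=\pi/(2\Delta)$. Let $F$ be holomorphic near the half-strip $\operatorname{Re}s\ge\frac12$, $|\operatorname{Im}s-t|\le H$. Suppose that $F(s)=1+O(e^{-b\operatorname{Re}s})$ there, for some $b>\Delta$. Then, summing over the zeros of $F$ in the half-strip,
$$\begin{aligned}4H\sum\cos(\Delta(\gamma-t))\sinh(\Delta(\beta-\tfrac12))={}&\int_{-H}^H\cos(\Delta u)\log|F(\tfrac12+it+iu)|\,du\\&+\sum_\pm\int_{1/2}^\infty\sinh(\Delta(\sigma-\tfrac12))\log|F(\sigma+it\pm iH)|\,d\sigma.\end{aligned}$$

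**(C) The Selberg–Tsang convolution formula** ([T1, Lemma 5], for the Fejér kernel). Put
$$K(u)=\frac\Delta{2\pi}\Big(\frac{\sin(\Delta u/2)}{\Delta u/2}\Big)^2,\qquad \mathcal L_\sigma(t)=\int_{\mathbb R}\log\zeta(\sigma+it+iu)K(u)\,du,$$
$$P_\sigma(t)=\sum_{2\le n\le e^\Delta}\frac{\Lambda(n)}{n^{\sigma+it}\log n}\Big(1-\frac{\log n}\Delta\Big).$$
The kernel $K$ is a probability density on $\mathbb R$. For $\frac12\le\sigma\le2$ and $t\neq0$,
$$\mathcal L_\sigma(t)=P_\sigma(t)+2\pi\sum_{\beta>\sigma}\int_0^{\beta-\sigma}K(\gamma-t-i\alpha)\,d\alpha-2\pi\int_0^{\max(1-\sigma,0)}K(-t-i\alpha)\,d\alpha.$$

## 3. A mollified second moment, uniform in the resonator

### An inequality for Dirichlet convolutions

The following use of Cauchy–Schwarz is related to Soundararajan's upper bound for the resonance ratio [So].

**Lemma 6.** Let $g$ be multiplicative, and put $G_p=\sum_{k\ge1}|g(p^k)|^2$. If $a(n)$ is supported on $n\le T$, then for every $\alpha>0$,
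$$\sum_n|(g*a)(n)|^2\le\exp\Big(\alpha\log T+\sum_pG_p\Big(1+\frac1{\alpha\log p}\Big)\Big)\sum_n|a(n)|^2.$$

*Proof.* The function $J(d)=d^\alpha\prod_{p\mid d}(1-p^{-\alpha})$ is positive and satisfies $\sum_{d\mid n}J(d)=n^\alpha$. By Cauchy–Schwarz,
$$|(g*a)(n)|^2\le n^\alpha\sum_{dm=n}\frac{|g(d)|^2|a(m)|^2}{J(d)}.$$
Summing over $n$ gives at most
$$T^\alpha\sum_m|a(m)|^2\prod_p\Big(1+\frac{G_p}{1-p^{-\alpha}}\Big).$$
Now use $(1-e^{-x})^{-1}\le1+1/x$. ∎

**Lemma 7.** Let $\operatorname{Re}z_1=\operatorname{Re}z_2=1$ and $v=2+|z_1-z_2|$. Define
$$g_{z_1,z_2}(n)=n^{-1/2}\sum_{jk=n}j^{-z_1/\ell}\mu(k)k^{-z_2/\ell}.$$
If $a$ is supported on $n\le T$, then $\|g_{z_1,z_2}*a\|_2\le e^{O(\sqrt v)}\|a\|_2$.

*Proof.* We have $g_{z_1,z_2}(p^k)=p^{-k(1/2+z_1/\ell)}(1-p^{(z_1-z_2)/\ell})$, and $z_1-z_2$ is purely imaginary. With $\eta=v/\ell$, it follows that
$$G_p\ll p^{-1-2/\ell}\min(1,\eta^2\log^2p).$$
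Split the primes at $\log p=1/\eta$ and at $\log p=\ell$. Mertens' estimates give
$$\sum_pG_p\ll\log v,\qquad\sum_p\frac{G_p}{\log p}\ll\eta.$$
Apply Lemma 6 with $\alpha=\sqrt v/\ell$, and recall that $\ell\asymp\log T$. ∎

### The mollifier

We need a cutoff whose transform decays fast enough to absorb $e^{O(\sqrt v)}$. We use the classical infinite convolution construction.

Let $\alpha_j=j^{-4/3}/\zeta(4/3)$, let $U_j$ be independent and uniform on $[-1,1]$, and put $\xi=\sum_{j\ge1}\alpha_jU_j\in[-1,1]$. The function
$$\Phi(z)=\mathbb Ee^{z\xi}=\prod_{j\ge1}\frac{\sinh(\alpha_jz)}{\alpha_jz}$$
is entire, even and real on $\mathbb R$, and $\Phi(0)=1$. We have $|\sinh z/z|\le e^{|\operatorname{Re}z|}\min(1,1/|z|)$. For large $|z|$, there are $\gg|z|^{3/4}$ indices $j$ with $\alpha_j|z|\ge e$. Hence, for an absolute $c>0$,
$$|\Phi(z)|\ll\exp\big(|\operatorname{Re}z|-c|z|^{3/4}\big).\tag{3}$$
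By Laplace inversion, for any $b>0$,
$$W(u):=\mathbb P(\xi>u)=\frac1{2\pi i}\int_{(b)}e^{-uz}\Phi(z)\frac{dz}z.\tag{4}$$
Thus $0\le W\le1$, with $W(u)=1$ for $u\le-1$ and $W(u)=0$ for $u\ge1$. Define
$$M(s)=\sum_n\frac{\mu(n)}{n^s}W\Big(\frac{\log(n/X^2)}\ell\Big),\qquad E(s)=\zeta(s)M(s)-1.$$
The coefficients of $M$ equal $\mu(n)$ for $n\le X$ and vanish for $n\ge X^3$. So for $\sigma\ge2$,
$$|E(\sigma+it)|\le\sum_{n>X}\frac{d(n)}{n^\sigma}\ll X^{5/4-\sigma}\le X^{-(\sigma-1/2)/2}.\tag{5}$$

**Proposition 8.** For every $R\in\mathcal R_\delta$,
$$\int_{T/4}^{4T}|E(\tfrac12+it)R(t)|^2\,dt\ll T\|R\|^2.$$

*Proof.* Let $s=\frac12+it$ with $T/4\le t\le4T$. Put $Q=\sqrt{t/2\pi}\le\sqrt T$ and
$$D(t)=\sum_nn^{-s}W\Big(\frac{\log(n/Q)}\ell\Big).$$

We first derive an approximate functional equation in the usual way. Let
$$J_\pm=\frac1{2\pi i}\int_{(\pm1)}\zeta(s+z/\ell)Q^{z/\ell}\Phi(z)\frac{dz}z.$$
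Then $J_+-J_-=\zeta(s)$. Move the line in $J_+$ to $\operatorname{Re}z=\ell$. By (3), the pole at $z=\ell(1-s)$ contributes $O(T^{-1})$. So (4) gives $J_+=D(t)+O(T^{-1})$.

In $J_\pm$, the range $|\operatorname{Im}z|>\ell\log T$ contributes $O(T^{-1})$, again by (3). In the rest of $J_-$, use the functional equation $\zeta(w)=\chi(w)\zeta(1-w)$ and Stirling's formula in the form
$$\chi(s+z/\ell)=\chi(s)Q^{-2z/\ell}\big(1+O(T^{-1}\log^2T)\big).$$
Here $|Q^{z/\ell}|\asymp1$ and $\zeta(1-s-z/\ell)\ll T^{1/3}$. Substituting $z\mapsto-z$, we get $J_-=-\chi(s)\overline{J_+}+O(T^{-1/2})$. Since $|\chi(s)|=1$,
$$|\zeta(s)|\le2|D(t)|+O(T^{-1/2}).$$
Also $M(s)\ll X^{3/2}\le T^{1/2}$, so $|E(s)|\ll|D(t)M(s)|+1$. By (A), it remains to bound the $L^2$ norm of $D(t)M(s)R(t)$.

Expand this product. Every term $n^{-it}$ with nonzero weight has $n\le QX\cdot X^3\cdot T^\delta\le T$. We may therefore restrict to $n\le T$ first, and then insert (4) for both weights:
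$$D(t)M(s)R(t)=\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}Q^{z_1/\ell}e^{2z_2}\Big(\sum_{n\le T}(g_{z_1,z_2}*a)(n)n^{-it}\Big)\frac{\Phi(z_1)\Phi(z_2)}{z_1z_2}\,dz_1\,dz_2.$$
The factor $Q^{z_1/\ell}e^{2z_2}$ is bounded. By Minkowski's inequality, (A), Lemma 7 and (3), the norm of the right side in $L^2[T/4,4T]$ is
$$\ll\sqrt T\,\|R\|\iint_{\mathbb R^2}\exp\Big(O\big(\sqrt{2+|y_1|+|y_2|}\big)-c|y_1|^{3/4}-c|y_2|^{3/4}\Big)dy_1\,dy_2\ll\sqrt T\,\|R\|.\qquad∎$$

## 4. The weighted density theorem

**Proposition 9.** Uniformly for $\sigma\ge\frac12$ and $R\in\mathcal R_\delta$,
$$\int_{T/3}^{3T}|E(\sigma+it)R(t)|^2\,dt\ll Te^{-2\Delta(\sigma-1/2)}\|R\|^2.$$

*Proof.* For $\sigma\ge2$, use (5) and (A). For $\frac12\le\sigma\le2$, take $\psi\in L^2[T/3,3T]$ of norm one and put
$$\Psi(z)=e^{z^2}X^{(z-1/2)/2}\int_{T/3}^{3T}E(z+it)R(t)\psi(t)\,dt.$$
This is holomorphic on the rectangle $\frac12\le\operatorname{Re}z\le2$, $|\operatorname{Im}z|\le\log T$. After Cauchy–Schwarz, we have $\Psi(z)\ll\sqrt T\|R\|$ on each side:

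- On the left side, $z=\frac12+iy$, apply Proposition 8 to $R(\cdot-y)$.
- On the right side, apply (5) and (A).
- On the horizontal sides, use $e^{z^2}\ll e^{-\log^2T}$, the bound $E(z+it)\ll T^{O(1)}$, and (A).

The maximum principle gives $\Psi(\sigma)\ll\sqrt T\|R\|$. Take the supremum over $\psi$, square, and recall that $X=e^{2\Delta}$. ∎

**Proof of Theorem 5.** Let $F=1-E^2=\zeta M(2-\zeta M)$. Every zero of $\zeta$ is a zero of $F$ of at least the same multiplicity, and $\log|F|\le|E|^2$. By (5), we may apply (B) with $b=2\Delta$. All terms on the left of (B) are nonnegative. Keeping only the zeros of $\zeta$ with $|\gamma-t|\le H/2$, we obtain
$$\begin{aligned}H\sum_{\substack{\beta>1/2\\|\gamma-t|\le H/2}}\sinh(\Delta(\beta-\tfrac12))\ll{}&\int_{-H}^H|E(\tfrac12+it+iu)|^2du\\&+\sum_\pm\int_{1/2}^\infty e^{\Delta(\sigma-1/2)}|E(\sigma+it\pm iH)|^2d\sigma.\end{aligned}$$
Multiply by $|R(t)|^2$ and integrate over $T/2-H\le t\le5T/2+H$. By Proposition 9 and shift invariance, the right side contributes $O(HT\|R\|^2)$. Hence
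$$\sum_{\substack{\beta>1/2\\T/2\le\gamma\le5T/2}}\sinh(\Delta(\beta-\tfrac12))\int_{\gamma-H/2}^{\gamma+H/2}|R(t)|^2dt\ll T\|R\|^2.\tag{6}$$
Finally, the Sobolev–Gallagher inequality gives
$$|R(\gamma)|^2\ll\frac1H\int_{\gamma-H/2}^{\gamma+H/2}\big(|R(t)|^2+|HR'(t)|^2\big)dt.$$
Since $H\asymp1/\log T$, the polynomial $HR'\in\mathcal R_\delta$ has norm $O(\|R\|)$. Apply (6) to $R$ and to $HR'$. ∎

## 5. The resonance method for $\log\zeta$

We first show that zeros off the line contribute $O(1)$ on average against any resonator.

**Proposition 10.** Uniformly for $\frac12\le\sigma\le2$ and $R\in\mathcal R_\delta$,
$$\int_T^{2T}|\mathcal L_\sigma(t)-P_\sigma(t)|\,|R(t)|^2dt\ll T\|R\|^2.$$

*Proof.* For real $u$ and $\alpha\ge0$ we have $K(u-i\alpha)\ll\Delta e^{\Delta\alpha}/(1+\Delta^2u^2)$. Let $t\in[T,2T]$. In (C), the last term and the zeros with $\gamma\notin[T/2,5T/2]$ contribute $O(e^{\Delta/2}T^{-1}\log T)=O(1)$. Since $e^x-1\le2\sinh x$ for $x\ge0$,
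$$|\mathcal L_\sigma(t)-P_\sigma(t)|\ll1+\sum_{\substack{\beta>1/2\\T/2\le\gamma\le5T/2}}\frac{\sinh(\Delta(\beta-\frac12))}{1+\Delta^2(t-\gamma)^2}.$$
The integral in the proposition is therefore
$$\ll T\|R\|^2+\int_{\mathbb R}\sum_{\substack{\beta>1/2\\T/2\le\gamma\le5T/2}}\sinh(\Delta(\beta-\tfrac12))|R(\gamma+u)|^2\frac{du}{1+\Delta^2u^2}.$$
Apply Theorem 5 to $R(\cdot+u)$. The remaining integral over $u$ equals $\pi/\Delta\ll1/\log T$. ∎

**Proposition 11.** Fix $0<\delta_0<\frac12$. For each $T$, let $f(p)$ be complex numbers indexed by the primes and vanishing for $p>x$. Suppose that, as $T\to\infty$ (possibly along a sequence),
$$x=T^{o(1)},\qquad\max_p|f(p)|=o(1),\qquad\sum_p|f(p)|^2\log p\le\delta_0\log T.$$
Then there are a probability density $w$ on $[T,2T]$ and real numbers $\omega_p=1+o(1)$, uniformly for $p\le x$, such that
$$\int\log\zeta(\sigma+it+ih)\,w(t)\,dt=\sum_{p\le x}\omega_p\overline{f(p)}\,p^{-\sigma-ih}+O(1)\tag{7}$$
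uniformly for $\frac12\le\sigma\le2$ and $0\le h\le1$. Moreover,
$$\int w(t)^2dt\ll T^{-1}\exp\Big(2\sum_p|f(p)|^2\Big).\tag{8}$$

*Proof.* Fix $\delta\in(\delta_0,\frac12)$ and put $L=T^\delta$. Extend $f$ to a multiplicative function supported on squarefree integers. Set
$$R(t)=\sum_{n\le L}f(n)n^{-it},\qquad\Pi=\prod_p(1+|f(p)|^2).$$

Choose a random integer $\mathbf n$ with $\mathbb P(\mathbf n=n)=|f(n)|^2/\Pi$. The events $p\mid\mathbf n$ are independent, with probabilities at most $|f(p)|^2=o(1)$. So $\log\mathbf n$ has mean at most $\delta_0\log T$ and variance at most $\log x\log T=o(\log^2T)$. By Chebyshev's inequality, $\mathbf n\le L/x$ with probability $1-o(1)$. Hence, uniformly for $p\le x$,
$$\|R\|^2=(1+o(1))\Pi,\qquad\sum_{m\le L/p,\ p\nmid m}|f(m)|^2=(1+o(1))\Pi.\tag{9}$$

Let $I=[5T/4,7T/4]$, and let $w_0$ be the probability density on $I$ proportional to $|R|^2$. By (A), $\int_I|R|^2=(1+o(1))T\Pi/2$.

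The polynomial $P_\sigma(t+h)R(t)$ has length at most $Le^\Delta$ and norm $O(e^{\Delta/2}\|R\|)$. Also $Le^{3\Delta/2}\le\sqrt T$, and $x\le e^\Delta$ for large $T$. So (A) gives
$$\int_IP_\sigma(t+h)|R(t)|^2dt=\frac T2\sum_{p\le x}\frac{\overline{f(p)}}{p^{\sigma+ih}}\Big(1-\frac{\log p}\Delta\Big)\sum_{\substack{m\le L/p\\p\nmid m}}|f(m)|^2+O(\sqrt T\,\Pi).$$
Higher prime powers give no diagonal terms, because $f$ is supported on squarefree integers. Now use (9), the bound $\log x=o(\Delta)$, and Proposition 10 for $R(\cdot-h)$. We obtain
$$\int\mathcal L_\sigma(t+h)w_0(t)\,dt=\sum_{p\le x}\omega_p\overline{f(p)}\,p^{-\sigma-ih}+O(1),$$
with real $\omega_p=1+o(1)$ independent of $\sigma$ and $h$.

The left side equals $\int_{\mathbb R}\log\zeta(\sigma+it+ih)w_1(t)\,dt$, where $w_1=w_0*K$ is a probability density. Outside $[T,2T]$ we have $w_1(t)\ll(T+|t|)^{-2}$. Also, by [Ti, Theorem 9.6(B)],
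$$\int_y^{y+1}|\log\zeta(\sigma+it)|\,dt\ll\log(|y|+2).$$
So the complement of $[T,2T]$ has $w_1$-mass $O(1/T)$ and contributes $O(T^{-1}\log T)$ to the integral. Let $w$ be the normalized restriction of $w_1$ to $[T,2T]$. Absorbing the normalizing factor into $\omega_p$ proves (7).

For (8), note that $\|w\|_2\ll\|w_1\|_2\le\|w_0\|_2$. The polynomial $R^2$ has length at most $T$, and its coefficients are bounded in modulus by $|f|*|f|$. So by (A),
$$\int_I|R|^4\ll T\prod_p\big(1+4|f(p)|^2+|f(p)|^4\big)\le T\,\Pi^2\exp\Big(2\sum_p|f(p)|^2\Big).$$
Divide by $(\int_I|R|^2)^2\asymp T^2\Pi^2$. ∎

## 6. Proofs of the main results

We choose resonators as in [So] and [IKT]. Given complex numbers $b_p$ supported on $p\le T^{o(1)}$, put
$$\Sigma=\sum_p\frac{|b_p|^2}{\log p},\qquad f(p)=\sqrt{\frac{\delta_0\log T}\Sigma}\,\frac{b_p}{\log p}.$$
Then $\sum|f(p)|^2\log p=\delta_0\log T$. If $\max|f(p)|=o(1)$, Proposition 11 applies, and
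$$\sum_p\omega_p\overline{f(p)}\,b_p=(1+o(1))\sqrt{\delta_0\Sigma\log T}.\tag{10}$$
To evaluate $\Sigma$ we use Mertens' theorem in the form
$$\sum_{u_0<\log p\le u_1}\frac{\log p}p\,\varphi(\log p)=\int_{u_0}^{u_1}\varphi(u)\,du+O\Big(\sup_{[u_0,u_1]}|\varphi|+\int_{u_0}^{u_1}|\varphi'|\Big).\tag{11}$$
Each lower bound comes from an average against a density. It therefore remains valid if any null set of $t$ is excluded.

### Proof of Theorem 1

Take $b_p=e^{-i\theta}p^{-\sigma}$ for $\log_2T<\log p\le\sqrt{\log T}$, and $b_p=0$ otherwise. By (11), $\Sigma\sim c_\kappa/\log_2T$. Since $p>\log T$, we have $f(p)\ll_\kappa(\log_2T)^{-1/2}$. By (7) and (10),
$$\int\operatorname{Re}\big(e^{-i\theta}\log\zeta(\sigma+it)\big)w(t)\,dt=(1+o(1))\sqrt{\frac{\delta_0c_\kappa\log T}{\log_2T}}.$$
As $\delta_0<\frac12$ is arbitrary, (2) follows. The case $\kappa=0$, $\theta=\pm\pi/2$ is the assertion for $S(t)$.

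For $S_1$ we use Littlewood's formula [Ti, Theorem 9.9]:
$$\pi S_1(t)=\int_{1/2}^2\log|\zeta(\sigma+it)|\,d\sigma+O(1).$$
On the same primes, take $b_p=\pm(p^{-1/2}-p^{-2})/(\pi\log p)$. Then $\Sigma\sim1/(3\pi^2(\log_2T)^3)$, and again $f(p)\ll(\log_2T)^{-1/2}$. Integrating the real part of (7) over $\sigma$ and using (10) gives
$$\pm\int S_1(t)w(t)\,dt=(1+o(1))\sqrt{\frac{\delta_0\log T}{3\pi^2(\log_2T)^3}}.$$
Let $\delta_0\to\frac12$. ∎

### Proof of Theorem 2

It suffices to prove the bound along any sequence of pairs $(T,h)$ with $T\to\infty$, $h\log T\to\infty$ and $h\log_2T\to0$. Take
$$b_p=\mp\frac{i\,(p^{-ih}-1)}{\pi\sqrt p}\qquad\text{for }\log_2T<\log p\le\sqrt{h^{-1}\log T},$$
and $b_p=0$ otherwise. The upper limit is $o(\log T)$. By (11),
$$\Sigma=\frac{4h}{\pi^2}\int_{h\log_2T}^{\sqrt{h\log T}}\frac{\sin^2(u/2)}{u^2}\,du+O(h^2)\sim\frac h\pi.$$
Since $|b_p|\le h\log p/\sqrt p$ and $p>\log T$, we have $f(p)\ll\sqrt h=o(1)$. Subtract (7) with shift $0$ from (7) with shift $h$, both at $\sigma=\frac12$. Then (10) gives
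$$\pm\int\big(S(t+h)-S(t)\big)w(t)\,dt=(1+o(1))\sqrt{\frac{\delta_0h\log T}\pi}+O(1).$$
The main term tends to infinity, and $\delta_0<\frac12$ is arbitrary. ∎

### Proof of Corollary 3

Fix $0<\varepsilon<\frac14$, and fix $r$ large in terms of $\varepsilon$. For $h=2\pi m/\log T$ with $m$ fixed, and $t\in[T,2T]$, formula (1) gives
$$N(t+h)-N(t)=m+S(t+h)-S(t)+o(1)\qquad(T\to\infty).$$

First take $m=r+(1-2\varepsilon)\sqrt r$. For every large $T$, Theorem 2 gives $t\in[T,2T]$ with
$$N(t+h)-N(t)\le m-(1-\varepsilon)\sqrt m+o(1)<r.$$
For $n=N(t)$ we then have $\gamma_{n+r}-\gamma_n>h$ and $\log\gamma_n\sim\log T$. So $\lambda_r\ge m/r$.

Next take $m=r-(1-2\varepsilon)\sqrt r$. Theorem 2 gives $t$ with
$$N(t+h)-N(t)\ge m+(1-\varepsilon)\sqrt m-o(1)\ge r+1.$$
So $(t,t+h]$ contains $r+1$ consecutive ordinates, and $\mu_r\le m/r$.

This proves the first assertion. The second follows because $\mu_r<1<\lambda_r$ for each of the finitely many remaining $r$, by [I]. ∎

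### Proof of Theorem 4

Let $V=V(T)$ be any function in the stated range. Put $x=T^{1/V^2}=T^{o(1)}$ and
$$B=\sum_{V^3<p\le x}\frac1p=\log(Y/3)+o(1).$$
We have $Y\ge c^{-2}$. So if $c$ is small enough, then $B\ge\max(20,\frac12\log Y)$. Take
$$f(p)=\mp\frac{2\pi iV}{B\sqrt p}\qquad(V^3<p\le x),$$
and $f(p)=0$ otherwise. Then
$$|f(p)|\le V^{-1/2},\qquad\sum_p|f(p)|^2\log p\le\tfrac14\log T,\qquad\sum_p|f(p)|^2=\frac{4\pi^2V^2}B.$$
Proposition 11 with $\delta_0=\frac14$ gives $\pm\int S(t)w(t)\,dt=(2+o(1))V$.

Let $\mathcal A=\{t\in[T,2T]:\pm S(t)\ge V\}$. Since $S(t)\ll\log T$, we must have $\int_{\mathcal A}w\gg1/\log T$. By Cauchy–Schwarz and (8),
$$\operatorname{meas}\mathcal A\gg\frac T{\log^2T}\exp\Big(-\frac{16\pi^2V^2}{\log Y}\Big).$$
Finally, $V^2/\log Y\ge\log_2T$. So the factor $\log^{-2}T$ and the implied constant are absorbed by taking $C=16\pi^2+3$. ∎

## References

[BS] A. Bondarenko and K. Seip, *Extreme values of the Riemann zeta function and its argument*, Math. Ann. 372 (2018), 999–1015.

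[CM] A. Chirre and K. Mahatab, *Large oscillations of the argument of the Riemann zeta-function*, Bull. Lond. Math. Soc. 53 (2021); arXiv:1904.11051.

[CS] J. B. Conrey and K. Soundararajan, *Real zeros of quadratic Dirichlet L-functions*, Invent. Math. 150 (2002), 1–44.

[CT] J. B. Conrey and C. L. Turnage-Butterbaugh, *On r-gaps between zeros of the Riemann zeta-function*, Bull. Lond. Math. Soc. 50 (2018); arXiv:1708.00030.

[D] A. Dobner, *Large deviations of the argument of the Riemann zeta function*, arXiv:2101.01747.

[HB] D. R. Heath-Brown, *Fractional moments of the Riemann zeta-function*, J. London Math. Soc. (2) 24 (1981), 65–78.

[I] S. Inoue, *A note on r-gaps between zeros of the Riemann zeta-function*, arXiv:2303.06613.

[IKT] S. Inoue, H. Kobayashi and Y. Toma, *Explicit extreme values of the argument of the Riemann zeta-function*, arXiv:2510.14309.

[M] H. L. Montgomery, *Extreme values of the Riemann zeta function*, Comment. Math. Helv. 52 (1977), 511–518.

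[MV] H. L. Montgomery and R. C. Vaughan, *Hilbert's inequality*, J. London Math. Soc. (2) 8 (1974), 73–82.

[Se1] A. Selberg, *Contributions to the theory of the Riemann zeta-function*, Arch. Math. Naturvid. 48 (1946), no. 5, 89–155.

[Se2] A. Selberg, *Contributions to the theory of Dirichlet's L-functions*, Skr. Norske Vid.-Akad. Oslo I (1946), no. 3.

[Sm] A. Sourmelidis, *Joint extreme values of L-functions on and off the critical line*, arXiv:2605.03665.

[So] K. Soundararajan, *Extreme values of zeta and L-functions*, Math. Ann. 342 (2008), 467–486.

[Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.

[T1] K.-M. Tsang, *Some Ω-theorems for the Riemann zeta-function*, Acta Arith. 46 (1986), 369–395.

[T2] K.-M. Tsang, *The large values of the Riemann zeta-function*, Mathematika 40 (1993), 203–214.

[Zs] S. Zhao, *Two-sided large oscillations of the argument of the Riemann zeta function and its iterates*, arXiv:2611.19383.

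[Zt] T. Zhao, *Density results for r-gaps between zeros of the Riemann zeta-function*, arXiv:2603.17334.
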